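\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\TC}{\textnormal{TC}}
\newcommand{\can}{\textnormal{can}}
\newcommand{\rig}{\textnormal{rig}}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

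\title[$K$-theory of hypersurface singularities]{On the algebraic $K$-theory of hypersurface singularities over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the orders of the $p$-adic $K$-groups, in all degrees above the dimension, of every isolated hypersurface singularity over a finite field of characteristic $p$. The groups vanish in one parity. In the other parity their order is a determinant of Frobenius on the $\ell$-adic vanishing cycles. No grading is assumed, and there is no restriction on $p$. For complete intersections we compute the corresponding Euler characteristic.

The main step is to extend Milne's formula for the $p$-part of a zeta value from smooth projective varieties to all proper local complete intersections. The proof does not use resolution of singularities.
\end{abstract}

\maketitle

\section{Introduction}

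Let $k=\bF_q$ be a finite field of characteristic $p$. In 1997 Hesselholt and Madsen \cite{HM97b} showed that the even relative $K$-groups of $k[x]/(x^a)$ vanish and that
\[
K_{2i-1}(k[x]/(x^a),(x))\cong \bW_{ai}(k)/V_a\bW_i(k),
\]
a group of order $q^{i(a-1)}$. Angeltveit, Gerhardt, Hill and Lindenstrauss \cite{AGHL} treated truncated polynomial algebras in several variables, Hesselholt \cite{He07} the coordinate axes in the plane, and Hesselholt and Nikolaus \cite{HN} the cusps $x^a=y^b$. See \cite{Sp,Su,Bo} for more recent treatments of truncated polynomial algebras.

The rings in this list are pointed monoid algebras, and the calculations proceed by splitting topological Hochschild homology into homogeneous pieces. A general singularity has no such splitting. Nevertheless the answers for the hypersurfaces in the list follow a pattern: every second group is zero, and the lengths of the others grow linearly. We prove that this happens for every isolated hypersurface singularity, and we identify the linear function.

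Let
\begin{equation}\label{eq:A}
A=k[[x_1,\ldots,x_e]]/(f_1,\ldots,f_c)
\end{equation}
be a complete intersection of dimension $d=e-c$ whose punctured spectrum is regular. By a \emph{smoothing} of $A$ we mean a flat projective scheme over a complete discrete valuation ring with residue field $k$ with the following two properties. Its generic fiber is smooth of pure dimension $d$. Its special fiber is smooth outside one rational point, where the completed local ring is $A$. Smoothings always exist (Lemma~\ref{l:smoothing}).

Choose a smoothing and a prime $\ell\ne p$. Let $\Phi$ be the $\bQ_\ell$-vector space of vanishing cycles at the singular point, that is, the reduced cohomology of the Milnor fiber, which lies in degree $d$. Put $\mu=\dim\Phi$, and let $F$ be a lift of the geometric Frobenius, acting on $\Phi$. We will see that $\det(F\mid\Phi)$ is, up to sign, a power of $p$. We write $|\det(F\mid\Phi)|$ for this power.

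\begin{theorem}\label{t:hyper}
Suppose $A=k[[x_0,\ldots,x_d]]/(f)$ is an isolated hypersurface singularity, and let $n\geq d+1$. If $n\equiv d\pmod 2$ then $K_n(A;\bZ_p)=0$. If $n=2i-d-1$ then $K_n(A;\bZ_p)$ is finite, and
\[
|K_{2i-d-1}(A;\bZ_p)|=\frac{q^{i\mu}}{|\det(F\mid\Phi)|}.
\]
\end{theorem}

Thus the growth of the $p$-adic $K$-groups counts the $\ell$-adic vanishing cycles. For $f=x^a$ we have $\mu=a-1$ and $\det F=\pm1$, whether or not $p$ divides $a$, and we recover the order found by Hesselholt and Madsen. For a plane curve singularity with delta invariant $\del$ and $r$ geometric branches the answer is
\[
|K_{2i-2}(A;\bZ_p)|=q^{i(2\delta-r+1)-\delta}\qquad(i\ge2).
\]
For a rational double point whose Dynkin diagram has $\mu$ vertices it is $|K_{2i-3}(A;\bZ_p)|=q^{(i-1)\mu}$ for $i\geq3$, in all characteristics. We determine orders only, and not the decomposition into cyclic groups.

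With more than one equation both parities occur, as the calculation in \cite{AGHL} shows. The right statement then concerns the syntomic complexes $\bZ_p(i)$ of Bhatt, Morrow and Scholze \cite{BMS}, whose shifts $\bZ_p(i)[2i]$ are the graded pieces of a filtration of topological cyclic homology.

\begin{theorem}\label{t:ci}
Let $A$ be as in \eqref{eq:A}. Then $K_n(A;\bZ_p)$ is finite for $n\ge d+1$. For $i>d$ the groups $H^j(A,\bZ_p(i))$ are finite, they vanish unless $d+1\le j\le e$, and
\[
\prod_{j=d+1}^{e}|H^j(A,\bZ_p(i))|^{(-1)^{j-d-1}}=\frac{q^{i\mu}}{|\det(F\mid\Phi)|}.
\]
\end{theorem}

The link between the primes $p$ and $\ell$ is the zeta function, and we deduce these local statements from a global one. Let $X$ be a proper local complete intersection over $k$, not necessarily reduced. Write $L^j$ for the $j$th derived exterior power of its cotangent complex, and put
\[
\chi(X,i)=\sum_{j=0}^{i}(-1)^j(i-j)\,\chi(X,L^j),
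\]
with dimensions taken over $k$. There is a Bockstein operator $\beta$ of degree one on $H^*(X,\bZ_p(i))$, which we recall in \S\ref{s:zeta}.

\begin{theorem}\label{t:zeta}
Let $X$ be a proper local complete intersection over $k$ and let $i\ge0$. Then $\bigoplus_jH^j(X,\bZ_p(i))$ is a finitely generated $\bZ_p$-module.
\begin{enumerate}
\item If $i>\dim X$ then this module is finite, and
\[
|\zeta(X,i)|_p^{-1}=q^{\chi(X,i)}\prod_j|H^j(X,\bZ_p(i))|^{(-1)^j}.
\]
\item For any $i$, write $\zeta(X,s)\sim\zeta^*\cdot(1-p^{i-s})^\rho$ as $s\to i$. If the cohomology groups $H^j_\beta$ of the complex $(H^*(X,\bZ_p(i)),\beta)$ are finite, then
\[
|\zeta^*|_p^{-1}=q^{\chi(X,i)}\prod_j|H^j_\beta|^{(-1)^j}.
\]
\end{enumerate}
\end{theorem}

For smooth projective $X$ this is a theorem of Milne \cite{Mi}, and the hypothesis in (2) is his semisimplicity hypothesis. Geisser \cite{Ge} studied singular varieties using the eh-topology and assuming resolution of singularities. Morin \cite{Mo} expressed the correction term through derived de Rham cohomology. Cohomology in the eh-topology does not see nilpotents, nor the groups in Theorem~\ref{t:hyper}, whereas the groups in Theorem~\ref{t:zeta} do.

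In dimension zero the analogous formula for $\bZ/p^n$ is due to Angeltveit \cite{An}. Antieau, Krause and Nikolaus \cite{AKN} extended it to finite chain rings and proved that the even $K$-groups of these rings eventually vanish. Those formulas come from a filtration which reduces the count to finitely many finite groups. In positive dimension the Frobenius contributes to the count. Moreover, the crystalline cohomology of a singular variety need not be finitely generated \cite{Bh14}, so the usual determinant of Frobenius is not available. Following Dwork and Serre \cite{Se} we use a Fredholm determinant instead. The observation which makes this possible is that the Nygaard filtration exhibits the Frobenius as a compact operator.

\subsection{Organization}
In \S\ref{s:crys} we recall the Nygaard filtration and compare the Frobenius on crystalline cohomology with the Frobenius on rigid cohomology. Theorem~\ref{t:zeta} is proved in \S\ref{s:zeta}. In \S\ref{s:K} we find the degrees in which the syntomic cohomology of an isolated singularity can be nonzero, and we relate it to $K$-theory. We prove Theorems~\ref{t:hyper} and \ref{t:ci} in \S\ref{s:ci}, and make them explicit for curves and surfaces in \S\ref{s:low}.

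\section{Crystalline cohomology}\label{s:crys}

All complexes are graded cohomologically. If $M$ is a complex with finite total cohomology, we put
\[
z(M)=\prod_j|H^j(M)|^{(-1)^j}.
\]

\subsection{The Nygaard filtration}
We use the following facts about quasisyntomic $\bF_p$-schemes, a class which includes all noetherian local complete intersections. They are proved in \cite[Theorems 1.12 and 1.15, and \S8]{BMS}.

Let $LW\Omega$ be the $p$-complete derived de Rham--Witt complex. Let $\cD$ be its completion for the Nygaard filtration, and let $\cD=\cN^0\leftarrow\cN^1\leftarrow\cdots$ be the completed filtration.
\begin{enumerate}
\item[(N1)] The quotient $\cN^m/\cN^{m+1}$ has a finite filtration with graded pieces $L^j[-j]$ for $0\le j\le m$.
\item[(N2)] The complex $\cD/p$ has a complete decreasing filtration with graded pieces $L^j[-j]$ for $j\geq0$.
\item[(N3)] The endomorphism $\varphi$ of $LW\Omega$ induced by the absolute Frobenius refines to a filtered map from the Nygaard filtration to the $p$-adic filtration. Hence $\varphi\colon\cD\to\cD$ factors through $LW\Omega$. We also get maps $\varphi_i\colon\cN^i\to\cD$ with $p^i\varphi_i=\varphi\circ\can$, and $\varphi_i$ is the limit of a map of towers
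\[
\{\cN^i/\cN^m\}_{m\ge i}\longrightarrow\{\cD/p^{m-i}\}_{m\geq i}.
\]
\item[(N4)] Put $\bZ_p(i)=\hofib(\can-\varphi_i\colon\cN^i\to\cD)$. Then $\TC$ has a complete decreasing filtration with graded pieces $\bZ_p(i)[2i]$ for $i\geq0$.
\item[(N5)] On a regular affine scheme,
\[
\bZ/p(i)\simeq\hofib\big(1-C^{-1}\colon\Omega^i\to\Omega^i/d\Omega^{i-1}\big)[-i],
\]
where $C^{-1}$ is the inverse Cartier operator.
\end{enumerate}
We also use that $\bZ/p(i)$ extends to a functor on simplicial commutative rings which preserves sifted colimits \cite[Theorem 5.1]{AMMN}. Together with Popescu's theorem, this reduces (N5) to the case of smooth $\bF_p$-algebras.

For the rest of this section and the next, $X$ is a proper local complete intersection over $k$. We regard it as a scheme over $\bF_p$, so that $\varphi$ is linear, and we abbreviate
\[
D=R\Gamma(X,\cD),\qquad N^i=R\Gamma(X,\cN^i).
\]

\begin{lemma}\label{l:finite}
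The complexes $N^i/N^m$ have finite cohomology, in a range of degrees independent of $i$ and $m$. Moreover $z(D/N^i)=q^{\chi(X,i)}$.
\end{lemma}

\begin{proof}
On an affine open subscheme embedded in $\mathbb A^b$, the cotangent complex is a two-term complex of vector bundles whose degree zero term has rank $b$. So $L^j[-j]$ is a complex of vector bundles in degrees $0,\ldots,b$, whatever $j$ is. The first claim follows from (N1) and properness. For the second, observe that $L^j[-j]$ occurs exactly $i-j$ times in $\cD/\cN^i$ when $j\le i$.
\end{proof}

\subsection{Comparison with rigid cohomology}
The rigid cohomology groups $H^j_\rig(X)$, taken over $\bQ_p$, are finite dimensional \cite{Be}. If $Z(T)$ is the rational function with $Z(p^{-s})=\zeta(X,s)$, then by \cite{ELS}
\begin{equation}\label{eq:trace}
Z(T)=\prod_j\det\big(1-T\varphi\mid H^j_\rig(X)\big)^{(-1)^{j+1}}.
\end{equation}
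The eigenvalues of $\varphi$ on these groups have $p$-adic valuation between $0$ and $\dim X$ \cite[Th\'eor\`eme 3.1.2]{CLS}.

We only need to compare $D[1/p]$ with rigid cohomology at the nonzero eigenvalues of $\varphi$. For this we use Dwork's observation that the Frobenius shrinks tubes; compare \cite{BO}.

\begin{proposition}\label{p:rigid}
Let $P\in\bQ_p[T]$ with $P(0)\neq0$. Then the cones of $P(\varphi)$ on $D[1/p]$ and on $R\Gamma_\rig(X)$ have isomorphic cohomology.
\end{proposition}

\begin{proof}
Call a $\varphi$-equivariant map $a\colon M\to M'$ \emph{harmless} if $\varphi$ acts nilpotently on the cohomology of its cone. After inverting $p$, a harmless map induces a quasi-isomorphism on the cones of $P(\varphi)$. If there is a map $b\colon M'\to M$ such that $ab$ and $ba$ both induce $\varphi$ on cohomology, then $\varphi$ kills the kernel and the cokernel of $H^*(a)$, so $a$ is harmless.

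By (N3) the map $R\Gamma(X,LW\Omega)\to D$ is harmless. Since $X$ is a local complete intersection, its source is the crystalline cohomology of $X$ over $\bZ_p$ \cite[Theorem 3.27]{Bh12}.

Choose a finite affine open cover of $X$. Embed each member in an affine space, and each intersection in the product of the corresponding affine spaces. Each intersection is then of the form $\Spec B/J$, with $B$ a polynomial ring over $\bZ_p$. Raising the variables to the $p$th power gives compatible Frobenius lifts $\varphi$ on the rings $B$. For $r$ a power of $p$, consider the subrings
\[
E_r=B[f^r/p: f\in J],\qquad E_{\mathrm{pd}}=B[f^n/n!: f\in J,\ n\geq1]
\]
of $B[1/p]$. The divided power envelope of $J$ is $p$-torsion free because $B/J$ is a local complete intersection, so it equals $E_{\mathrm{pd}}$. Since $f^p/p=(p-1)!\,f^p/p!$, since $p^n/n!\in\bZ_p$, and since $\varphi(f)\equiv f^p\pmod p$, we have
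\[
E_p\subset E_{\mathrm{pd}}\subset E_1,\qquad \varphi(E_r)\subset E_{pr}\subset E_r .
\]
Complete these rings at $p$, invert $p$, and form the total \v Cech--de Rham complexes $M_r$ and $M_{\mathrm{pd}}$ of the cover. The displayed inclusions show that the maps $M_p\to M_{\mathrm{pd}}$ and $M_{pr}\to M_r$ are harmless.

Now $M_{\mathrm{pd}}$ computes crystalline cohomology with $p$ inverted. The ring $\widehat E_r[1/p]$ is the ring of functions on the closed tube of radius $|p|^{1/r}$, and these affinoids exhaust the open tube. So the homotopy limit of the $M_r$ computes the convergent cohomology of $X$, which is its rigid cohomology because $X$ is proper. Cones commute with homotopy limits, and the result follows.
\end{proof}

\section{Zeta values}\label{s:zeta}

We call a $\bZ_p$-module a \emph{lattice} if it is the $p$-completion of a free module. A map of lattices is \emph{compact} if it is a $p$-adic limit of maps of finite rank. We recall two facts from \cite{Se} about a compact operator $g$ on a Banach space over $\bQ_p$.

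First, $g$ has a Fredholm determinant $\det(1-Tg)$. This is an entire function of $T$ which depends continuously on $g$. Its order of vanishing at $\alpha^{-1}$ is the dimension of the generalized $\alpha$-eigenspace, and $1-g$ is invertible if $\det(1-g)\ne0$.

Second, if $P$ is a polynomial with $P(0)\ne0$, the space splits canonically as the sum of a finite dimensional subspace on which $P(g)$ is nilpotent and a closed subspace on which $P(g)$ is invertible. This is the Riesz decomposition.

\subsection{The Frobenius as a compact operator}
Write $(-)^*=\Hom(-,\bZ_p)$.

\begin{proposition}\label{p:model}
Fix $i\ge0$. There are bounded complexes of lattices $C\subset C'$, with $C'/C$ finite in each degree, and a chain map $g\colon C\to C'$ which is compact in each degree, such that
\[
C^*\simeq D,\qquad (C')^*\simeq N^i,
\]
the dual of the inclusion is $\can$, and the dual of $g$ is $\varphi_i$.
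\end{proposition}

\begin{proof}
By Lemma~\ref{l:finite} the $N^i/N^m$ are perfect complexes of $\bZ_p$-modules of uniformly bounded amplitude. Let $(-)^\vee$ denote the derived dual. Choose a bounded free resolution of $\colim_m(N^i/N^m)^\vee$ and let $C'$ be its $p$-completion. Then
\[
(C')^*\simeq\lim_mN^i/N^m=N^i.
\]
Define $C$ in the same way from $D$. The map $\can$ is dual to a map $C\to C'$ with cone $(D/N^i)^\vee[1]$. This cone is equivalent to a bounded complex $Q$ of finite groups. Represent the map to the cone by a chain map $C'\to Q$, and make it surjective by adding a finite acyclic complex of free modules to $C'$. We may then replace $C$ by its kernel.

The map of towers in (N3) gives a class in $H^0$ of
\[
\lim_n\,\colim_m\,(N^i/N^m)^\vee\otimes^L D/p^n\simeq\lim_n\,(C'\otimes C^*)/p^n .
\]
The right hand side is the degreewise $p$-completion of the tensor product of two bounded complexes of torsion free modules. A cycle representing our class therefore defines a chain map $g\colon C\to C'$ which has finite rank modulo every power of $p$. By construction its dual is $\varphi_i$.
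\end{proof}

Since $C[1/p]=C'[1/p]$, we can regard the component $g^j$ of $g$ in degree $j$ as a compact operator on the Banach space $C^j[1/p]$. The dual of $g$ is then the endomorphism $p^{-i}\varphi$ of $D[1/p]$.

\begin{lemma}\label{l:det}
We have $\prod_j\det(1-Tg^j)^{(-1)^{j+1}}=Z(p^{-i}T)$.
\end{lemma}

\begin{proof}
Let $P\in\bQ_p[T]$ be irreducible with $P(0)\neq0$. The Riesz decompositions are canonical, so they split the complex $C[1/p]$ as $V\oplus W$. Here $V$ is finite dimensional, and $P(g)$ is nilpotent on $V$ and invertible on $W$. Dualizing, we see that for large $r$ the cone of $P(p^{-i}\varphi)^r$ on $D[1/p]$ has cohomology $H^j(V^\vee)\oplus H^{j+1}(V^\vee)$ in degree $j$.

On rigid cohomology the corresponding group is $H^j_P\oplus H^{j+1}_P$, where $H^j_P\subset H^j_\rig(X)$ is the generalized kernel of $P(p^{-i}\varphi)$. Proposition~\ref{p:rigid} and induction on $j$ give $\dim H^j(V^\vee)=\dim H^j_P$. Hence
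\[
\sum_j(-1)^j\dim V^j=\sum_j(-1)^j\dim H^j_P .
\]
By \eqref{eq:trace}, the two sides of the asserted identity have the same zeros and poles. Both are quotients of entire functions with value $1$ at $T=0$, and a $p$-adic entire function is determined up to a constant by its zeros.
\end{proof}

\begin{lemma}\label{l:index}
Let $M\subset M'$ be lattices with $M'/M$ finite, and let $h\colon M\to M'$ be compact with $\det(1-h)\ne0$. Then $1-h\colon M\to M'$ is injective, and its cokernel has order $|M'/M|\cdot|\det(1-h)|_p^{-1}$.
\end{lemma}

\begin{proof}
The operator $1-h$ is invertible on $M[1/p]$. So neither $(1-h)M$ nor $|\det(1-h)|_p$ changes under a small perturbation of $h$, and we may assume that $h$ has finite rank. Choose a finite dimensional subspace $V\subset M[1/p]$ which contains the image of $h$ and a set of representatives for $M'/M$. Then $1-h$ induces the identity map from $M/(M\cap V)$ to $M'/(M'\cap V)$. This reduces the claim to the map $M\cap V\to M'\cap V$ of free modules of finite rank, where it is elementary.
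\end{proof}

\subsection{Euler characteristics}
For $a\in p\bZ_p$ put
\[
\cK_a=\hofib\big(\can-(1+a)\varphi_i\colon N^i\to D\big),
\]
so that $\cK_0=R\Gamma(X,\bZ_p(i))$.

\begin{proposition}\label{p:twist}
For all sufficiently small $a\ne0$ the complex $\cK_a$ has finite cohomology, and
\[
z(\cK_a)=q^{-\chi(X,i)}\,\big|Z\big((1+a)p^{-i}\big)\big|_p^{-1}.
\]
\end{proposition}

\begin{proof}
The zeros of a Fredholm determinant are isolated. So for small $a\neq0$, Lemma~\ref{l:index} applies to $(1+a)g^j$ for every $j$. The cokernel $Q_a$ of $1-(1+a)g\colon C\to C'$ is thus a bounded complex of finite groups, and
\[
z(Q_a)=z(C'/C)\prod_j|\det(1-(1+a)g^j)|_p^{(-1)^{j+1}} .
\]
The derived dual of $Q_a$ is $\cK_a$, and that of $C'/C$ is $(D/N^i)[-1]$. Derived duality inverts $z$, and so does a shift by one. Now apply Lemmas~\ref{l:finite} and \ref{l:det}.
\end{proof}

It remains to let $a$ tend to zero, which we do as in Iwasawa theory. Let $\Lambda=\bZ_p[[\epsilon]]$ and
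\[
\cK=\hofib\big(\can-(1+\epsilon)\varphi_i\colon N^i[[\epsilon]]\to D[[\epsilon]]\big).
\]
Then $\cK/(\epsilon-a)\simeq\cK_a$. The operator $\beta$ of the introduction is the $\epsilon$-Bockstein on $H^*(\cK_0)$. Up to sign it is the composite
\[
H^j(X,\bZ_p(i))\to H^j(N^i)\xrightarrow{\can}H^j(D)\to H^{j+1}(X,\bZ_p(i)).
\]

\begin{proof}[Proof of Theorem \ref{t:zeta}]
The complex $\cK_a/p$ does not depend on $a$, so it has finite cohomology by Proposition~\ref{p:twist}. Since $\cK$ is $(p,\epsilon)$-complete, it is a perfect complex of $\Lambda$-modules. In particular $\cK_0$ is perfect over $\bZ_p$.

We prove (2). Let $M^j=H^j(\cK)$, and let $\theta^j\colon M^j[\epsilon]\to M^j/\epsilon$ be the map induced by the identity. There are exact sequences
\[
0\to M^j/\epsilon\to H^j(\cK_0)\to M^{j+1}[\epsilon]\to0,
\]
and $\beta$ is induced by $\theta^{j+1}$. So $H^j_\beta$ is an extension of $\ker\theta^{j+1}$ by $\operatorname{coker}\theta^j$. By hypothesis these groups are finite, and it follows that $M^j$ is a torsion module. Write its characteristic power series as $\epsilon^{r_j}h_j(\epsilon)$ with $h_j(0)\ne0$. Then
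\[
\frac{|\operatorname{coker}\theta^j|}{|\ker\theta^j|}=|h_j(0)|_p^{-1},\qquad
\frac{|M^j/(\epsilon-a)|}{|M^j[\epsilon-a]|}=|a^{r_j}h_j(0)|_p^{-1}
\]
for small $a\neq0$. Indeed, both formulas are invariant under pseudo-isomorphism, and they are clear for direct sums of modules of the form $\Lambda/(h)$. Consequently there is an integer $r$ such that
\[
z(\cK_a)=|a|_p^{-r}\prod_j|H^j_\beta|^{(-1)^j}
\]
for all small $a\ne0$. On the other hand, Proposition~\ref{p:twist} gives
\[
z(\cK_a)=q^{-\chi(X,i)}|a|_p^{-\rho}|\zeta^*|_p^{-1}
\]
for all small $a\neq0$. Comparing the two expressions yields $r=\rho$ and the formula in (2).

If $i>\dim X$, then $p^i$ is not an eigenvalue of $\varphi$ on $H^*_\rig(X)$. So $\rho=0$, and $\cK_0[1/p]=0$ by Proposition~\ref{p:rigid}. Thus $\cK_0$ has finite cohomology, and (1) is a special case of (2).
\end{proof}

\section{Algebraic $K$-theory calculations}\label{s:K}

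We now return to the local ring $A$ of \eqref{eq:A}. Let $\fm$ be its maximal ideal and $U$ its punctured spectrum, and let $R\Gamma_\fm$ denote the homotopy fiber of restriction to $U$. The scheme $U$ is regular and $\Omega^1_U$ is locally free of rank $d$. So by (N5),
\begin{equation}\label{eq:U}
H^j(U,\bZ_p(i))=0\quad\text{if $j<i$ or $i>d$.}
\end{equation}
We bound the syntomic cohomology of $A$ from below using depth, and from above using a resolution by power series rings.

\begin{lemma}\label{l:lower}
For all $i\geq 0$, the group $H^j_\fm(A,\bZ_p(i))$ is zero for $j<d$ and torsion free for $j=d$.
\end{lemma}

\begin{proof}
The cotangent complex of $A$ is $[A^c\to A^e]$, so each $L^m[-m]$ is a complex of finite free modules in nonnegative degrees. Since $A$ has depth $d$, the complex $R\Gamma_\fm(L^m[-m])$ lies in degrees $\ge d$. The functor $R\Gamma_\fm$ commutes with homotopy limits. So by (N1) and (N2) the same bound holds for $R\Gamma_\fm$ of each of $\cN^i$, $\cD$, $\cD/\cN^i$ and $\cD/p$.

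This gives the vanishing, and it gives injections
\[
H^d_\fm(\bZ_p(i))\hookrightarrow H^d_\fm(\cN^i)\hookrightarrow H^d_\fm(\cD).
\]
The last group is torsion free because $H^{d-1}_\fm(\cD/p)=0$.
\end{proof}

\begin{lemma}\label{l:upper}
For $i\ge1$ we have $H^j(A,\bZ_p(i))=0$ for $j>e$.
\end{lemma}

\begin{proof}
By $p$-completeness it is enough to prove this for $\bZ/p(i)$.

First consider a power series ring $R=k[[t_1,\ldots,t_b]]$. Give $t_l$ and $dt_l$ weight one. The inverse Cartier operator lifts to the additive endomorphism $h\,dt_I\mapsto h^pt_I^{p-1}dt_I$ of $\Omega^i_R$. This multiplies weights by $p$, so it is topologically nilpotent when $i\ge1$. Hence $1-C^{-1}$ is surjective. By (N5), $\bZ/p(i)(R)$ is concentrated in degree $i$, and it vanishes if $b<i$.

Now let $S=k[[x_1,\ldots,x_e]]$. We have $A=S\otimes^L_{k[t_1,\ldots,t_c]}k$, where $t_l\mapsto f_l$. Take the bar construction in each of the variables $t_l$ separately, and complete every term at the origin. The result is a $c$-fold simplicial ring $S_\bullet$ whose term in degree $(n_1,\ldots,n_c)$ is a power series ring in $e+n$ variables, where $n=n_1+\cdots+n_c$.

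Its realization is still $A$. To see this, filter each term by powers of the maximal ideal. The standard map from the Koszul complex of $f_1,\ldots,f_c$ to the total complex of $S_\bullet$ is filtered if the exterior generators are given weight one. On associated graded objects it is the comparison between the Koszul and bar resolutions for polynomial rings, so it is a quasi-isomorphism there. Both filtrations are complete.

Thus $\bZ/p(i)(A)$ is the realization of $\bZ/p(i)(S_\bullet)$. A term of total simplicial degree $n$ contributes only to cohomological degree $i-n$, and only if $e+n\ge i$. In that case $i-n\le e$.
\end{proof}

\begin{lemma}\label{l:localglobal}
Let $X$ be a $k$-scheme of finite type and pure dimension $d$. Suppose that $X$ is a local complete intersection and is smooth outside a finite set $\Sigma$. Then for $i>d$,
\[
R\Gamma(X,\bZ_p(i))\simeq\bigoplus_{x\in\Sigma}\bZ_p(i)(\widehat\cO_{X,x}).
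\]
\end{lemma}

\begin{proof}
By (N5), $\bZ_p(i)$ vanishes on $X-\Sigma$ and on the punctured spectra. So we may replace both sides by cohomology with supports at the points of $\Sigma$. The cotangent complex of the $F$-finite ring $\cO_{X,x}$ commutes with completion, and local cohomology is unchanged by completion. So the two sides agree when $\bZ_p(i)$ is replaced by $L^m$. By (N1) they agree for $\cN^i$ and $\cD$, and hence for $\bZ_p(i)$.
\end{proof}

To apply Theorem~\ref{t:zeta} we need to place $A$ on a projective variety.

\begin{lemma}\label{l:smoothing}
The ring $A$ has a smoothing.
\end{lemma}

\begin{proof}
The $f_l$ and their maximal Jacobian minors generate an ideal of finite colength. By Newton's method (see \cite[\S I]{El}), there is an $N$ such that the isomorphism class of $A$ depends only on the $f_l$ modulo $(x_1,\ldots,x_e)^N$.

Poonen's Bertini theorem \cite[Theorem 1.2]{Po} provides hypersurfaces in $\bP^e_k$ with a prescribed $N$-jet at the origin which meet a given smooth subscheme of $\bP^e_k-\{0\}$ transversally. Applying it $c$ times gives a complete intersection $X\subset\bP^e_k$ which is smooth away from the origin and has completed local ring $A$ there. Lift its equations to $k[[t]]$. Any such lift is flat. The lifts are Zariski dense in the space of all systems of equations of the given degrees over $k((t))$, so some lift has smooth generic fiber.
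\end{proof}

\begin{proposition}\label{p:range}
For $i>d$ the groups $H^j(A,\bZ_p(i))$ are finite, and they vanish unless $d+1\le j\le e$. For $n\ge d+1$ the group $K_n(A;\bZ_p)$ is finite. If $c=1$ and $n\geq d+1$, then
\[
K_n(A;\bZ_p)\cong\begin{cases}H^{d+1}(A,\bZ_p(i))&n=2i-d-1,\\0&n\equiv d\pmod2.\end{cases}
\]
\end{proposition}

\begin{proof}
Let $i>d$. Finiteness follows from Lemmas~\ref{l:localglobal} and \ref{l:smoothing} and Theorem~\ref{t:zeta}. By \eqref{eq:U} we have $H^j(A,\bZ_p(i))=H^j_\fm(A,\bZ_p(i))$. By Lemma~\ref{l:lower} this group vanishes for $j<d$. For $j=d$ it is finite and torsion free, so it vanishes too. Lemma~\ref{l:upper} covers $j>e$.

The cyclotomic trace $K_n(A;\bZ_p)\to\TC_n(A)$ is an isomorphism for $n\ge0$. This holds for the finite field $k$ by \cite{HM97a}, and it passes to the henselian local ring $A$ by \cite[Theorem A]{CMM}.

If $i\le d$, then \eqref{eq:U} and Lemma~\ref{l:lower} show that $\bZ_p(i)(A)$ lies in cohomological degrees $\geq i$. So $\bZ_p(i)(A)[2i]$ has no homotopy above degree $d$. Therefore only the weights $i>d$ in (N4) contribute to $\TC_n(A)$ for $n\geq d+1$. Their homotopy groups are finite and lie in degrees $2i-e,\ldots,2i-d-1$. This proves that $K_n(A;\bZ_p)$ is finite. If $c=1$, each weight occupies the single degree $2i-d-1$, and there is no room for differentials or extensions.
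\end{proof}

\section{Calculations for complete intersections}\label{s:ci}

For large $i$, Theorem~\ref{t:zeta} compares two invariants of $X$. The zeta function depends on the topology of $X$, while $\chi(X,i)$ is constant in flat families and so depends on the topology of a nearby smooth fiber. Vanishing cycles measure the difference. The singularities need not be isolated for this.

Let $\cX$ be a flat projective scheme over a complete discrete valuation ring with residue field $k$. Suppose that the special fiber $X$ is a local complete intersection, and that the geometric generic fiber $Y$ is smooth of pure dimension $d$. Write $\bar X=X\otimes\bar k$. The vanishing cycles fit into a Galois equivariant triangle
\begin{equation}\label{eq:van}
R\Gamma(\bar X,\bQ_\ell)\to R\Gamma(Y,\bQ_\ell)\to R\Gamma(\bar X,R\Phi\,\bQ_\ell).
\end{equation}

\begin{theorem}\label{t:van}
For $i>d$,
\[
z\big(R\Gamma(X,\bZ_p(i))\big)=\pm\prod_j\det\big(q^{-i}F\mid H^j(\bar X,R\Phi\,\bQ_\ell)\big)^{(-1)^j}.
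\]
\end{theorem}

\begin{proof}
Let $\chi_X$ and $\chi_Y$ be the $\ell$-adic Euler characteristics of $\bar X$ and $Y$. Let $\Delta_X$ and $\Delta_Y$ be the products $\prod_j\det(F\mid H^j)^{(-1)^j}$ for these two schemes.

We first evaluate the zeta value. By Grothendieck's trace formula, $\zeta(X,s)$ is a rational function of $T=q^{-s}$ which is asymptotic to $\Delta_X^{-1}(-T)^{-\chi_X}$ as $T\to\infty$. So $\Delta_X$ is a rational number independent of $\ell$. It is an $\ell$-adic unit for each $\ell\neq p$, and hence it is a power of $p$ up to sign. By the bound on eigenvalues following \eqref{eq:trace}, each reciprocal zero or pole $\alpha$ of this rational function satisfies $|\alpha q^{-i}|_p>1$. Therefore $|1-\alpha q^{-i}|_p=|\alpha q^{-i}|_p$, and
\begin{equation}\label{eq:zetaside}
|\zeta(X,i)|_p^{-1}=|\Delta_Xq^{-i\chi_X}|_p=\pm\,q^{i\chi_X}\Delta_X^{-1}.
\end{equation}

Next we evaluate the correction term. The relative cotangent complex of $\cX$ is perfect, so $\chi(X,L^j)=\chi(Y,\Omega^j)$. The integers $(-1)^j\chi(Y,\Omega^j)$ vanish for $j>d$. They are symmetric under $j\mapsto d-j$ by Serre duality, and their sum is the top Chern number $\chi_Y$. Hence
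\begin{equation}\label{eq:hodgeside}
\chi(X,i)=(i-d/2)\chi_Y .
\end{equation}
Poincar\'e duality on $Y$ gives $\Delta_Y^2=q^{d\chi_Y}$, so $q^{-\chi(X,i)}=\pm\,q^{-i\chi_Y}\Delta_Y$.

By Theorem~\ref{t:zeta} and \eqref{eq:zetaside},
\[
z\big(R\Gamma(X,\bZ_p(i))\big)=\pm\,q^{-i(\chi_Y-\chi_X)}\Delta_Y/\Delta_X .
\]
In view of \eqref{eq:van}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:hyper} and \ref{t:ci}]
Apply Theorem~\ref{t:van} to a smoothing of $A$. The complex $R\Phi\,\bQ_\ell$ is supported at the singular point. Since this is an isolated complete intersection singularity, the complex is concentrated in degree $d$ \cite[Corollaire 2.10]{Il}. By Lemma~\ref{l:localglobal} we get
\[
z(\bZ_p(i)(A))^{(-1)^{d+1}}=\pm\frac{q^{i\mu}}{\det(F\mid\Phi)}\qquad(i>d).
\]
In particular $\det(F\mid\Phi)$ is a power of $p$ up to sign. Together with Proposition~\ref{p:range}, this proves both theorems.
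\end{proof}

\begin{example}
Suppose $d=0$. Then $\mu=\dim_kA-1$, and $F$ permutes the points of the generic fiber, so its determinant is $\pm1$. If $e=2$, then only $H^1$ and $H^2$ occur, and Theorem~\ref{t:ci} says that
\[
\frac{|K_{2i-1}(A;\bZ_p)|}{|K_{2i-2}(A;\bZ_p)|}=q^{i(\dim_kA-1)}\qquad(i\ge2).
\]
We compare this with the known groups for $A=k[x,y]/(x^a,y^b)$ with $p\nmid ab$. By \cite{AGHL}, the multi-relative groups in degrees $2i-1$ and $2i-2$ have orders $q^{\binom{i+1}2(a-1)(b-1)}$ and $q^{\binom i2(a-1)(b-1)}$. The two one-variable summands contribute $q^{i(a-1)}$ and $q^{i(b-1)}$ in degree $2i-1$. The resulting quotient is $q^{i(ab-1)}$, as it should be.
\end{example}

\section{Calculations for curves and surfaces}\label{s:low}

In low dimensions it is convenient to compare $X$ with a resolution $\widetilde X$. We have $\bZ_p(i)=0$ on $\widetilde X$ for $i>d$. So applying Theorem~\ref{t:zeta} to both schemes gives
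\begin{equation}\label{eq:res}
z\big(R\Gamma(X,\bZ_p(i))\big)=q^{\chi(\widetilde X,i)-\chi(X,i)}\left|\frac{\zeta(\widetilde X,i)}{\zeta(X,i)}\right|_p .
\end{equation}
In the next two proofs $X$ is the special fiber of a smoothing of $A$, and $Y$ is the geometric generic fiber.

\begin{cor}\label{c:curve}
Let $A=k[[x,y]]/(f)$ be reduced, with normalization $\widetilde A$. Put $\delta=\dim_k\widetilde A/A$, and let $r$ be the number of branches over $\bar k$. Then for $i\geq2$,
\[
K_{2i-1}(A;\bZ_p)=0,\qquad|K_{2i-2}(A;\bZ_p)|=q^{i(2\delta-r+1)-\delta}.
\]
\end{cor}

\begin{proof}
Let $\widetilde X$ be the normalization of $X$. By \eqref{eq:hodgeside} we have $\chi(X,i)=(2i-1)\chi(\cO_X)$, and likewise for $\widetilde X$. So $\chi(\widetilde X,i)-\chi(X,i)=(2i-1)\delta$. The Euler factor of a closed point of degree $m$ has $p$-adic absolute value $q^{-im}$ at $s=i$. Hence the second factor in \eqref{eq:res} is $q^{-i(r-1)}$. Now use Lemma~\ref{l:localglobal} and Proposition~\ref{p:range}.
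\end{proof}

For the node this gives $|K_{2m}|=q^m$, in agreement with \cite{He07}. For the cusp $x^a=y^b$, with $a$ and $b$ coprime, it gives $|K_{2m}|=q^{(2m+1)(a-1)(b-1)/2}$, in agreement with \cite{HN}.

\begin{cor}
Let $A=k[[x,y,z]]/(f)$ be a rational double point whose minimal resolution has $\mu$ exceptional curves over $\bar k$. Then for $i\geq3$,
\[
K_{2i-2}(A;\bZ_p)=0,\qquad|K_{2i-3}(A;\bZ_p)|=q^{(i-1)\mu}.
\]
\end{cor}

\begin{proof}
Let $\widetilde X$ be the minimal resolution. The singularity is rational and the resolution is crepant, so $\widetilde X$, $X$ and $Y$ have the same $\chi(\cO)$ and the same $K^2$. By Noether's formula $\widetilde X$ and $Y$ have the same Euler characteristic. Hence $\chi(\widetilde X,i)=\chi(X,i)$ by \eqref{eq:hodgeside}.

The exceptional divisor is geometrically a tree of projective lines. If $\sigma$ is the permutation matrix of Frobenius on its components, then $\zeta(\widetilde X,i)/\zeta(X,i)=\det(1-q^{1-i}\sigma)^{-1}$. This has $p$-adic absolute value $q^{-(i-1)\mu}$. The left hand side of \eqref{eq:res} is $|H^3(A,\bZ_p(i))|^{-1}$, and the result follows.
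\end{proof}

Finally, the local groups determine the global ones in high degrees. For curves they determine the $p$-torsion in the integral $K$-groups.

\begin{cor}
Let $X$ be a separated $k$-scheme of finite type and pure dimension $d\geq 1$ whose only singularities are isolated hypersurface singularities. Then for $n\geq d+1$,
\[
K_n(X;\bZ_p)\cong\bigoplus_{x\ \mathrm{singular}}K_n(\widehat\cO_{X,x};\bZ_p).
\]
If $d=1$ and $n\ge2$, then $K_n(X)$ is finite and this is its $p$-primary part.
\end{cor}

\begin{proof}
The residue fields of $X$ have $p$-rank at most $d$. By the asymptotic comparison theorem of \cite{CMM}, the fiber of $K/p\to\TC/p$ on each affine open subscheme has no homotopy in degrees $\ge d$. The same then holds on $X$, so $K_n(X;\bZ_p)=\TC_n(X)$ for $n\geq d+1$. As in the proof of Proposition~\ref{p:range}, only the weights $i>d$ contribute to these groups, and Lemma~\ref{l:localglobal} applies.

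Suppose $d=1$, and consider the conductor square of the normalization $\widetilde X\to X$. Its birelative $K$-groups are killed by a power of $p$ \cite{GH}. The $K$-groups of $\widetilde X$ and of the two conductor subschemes are finitely generated, and they are finite in degrees $\ge2$; for $\widetilde X$ this is the theorem of Quillen and Harder \cite{Ha}. So for $n\geq2$ the group $K_n(X)$ has bounded exponent and finite prime-to-$p$ part, and the $p$-primary torsion of $K_{n-1}(X)$ has bounded exponent. It follows that $K_n(X;\bZ_p)$ is the $p$-primary part of $K_n(X)$. It is finite by Corollary~\ref{c:curve}, applied over the residue fields of the singular points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} V.~Angeltveit, \emph{On the algebraic $K$-theory of Witt vectors of finite length}, arXiv:1101.1866.

\bibitem{AGHL} V.~Angeltveit, T.~Gerhardt, M.~A.~Hill and A.~Lindenstrauss, \emph{On the algebraic $K$-theory of truncated polynomial algebras in several variables}, J. K-Theory 13 (2014).

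\bibitem{AKN} B.~Antieau, A.~Krause and T.~Nikolaus, \emph{On the $K$-theory of $\mathbf Z/p^n$}, arXiv:2405.04329.

\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem{Be} P.~Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997).

\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

\bibitem{Bh12} B.~Bhatt, \emph{$p$-adic derived de Rham cohomology}, arXiv:1204.6560.

\bibitem{Bh14} B.~Bhatt, \emph{Torsion in the crystalline cohomology of singular varieties}, Doc. Math. 19 (2014).

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem{Bo} T.~Bouis, \emph{On the motivic cohomology of some singular rings}, arXiv:2608.05220.

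\bibitem{CLS} B.~Chiarellotto and B.~Le Stum, \emph{Pentes en cohomologie rigide et $F$-isocristaux unipotents}, Manuscripta Math. 100 (1999).

\bibitem{CMM} D.~Clausen, A.~Mathew and M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).

\bibitem{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973).

\bibitem{ELS} J.-Y.~\'Etesse and B.~Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).

\bibitem{Ge} T.~Geisser, \emph{Arithmetic cohomology over finite fields and special values of $\zeta$-functions}, Duke Math. J. 133 (2006).

\bibitem{GH} T.~Geisser and L.~Hesselholt, \emph{On relative and bi-relative algebraic $K$-theory of rings of finite characteristic}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Ha} G.~Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. 42 (1977).

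\bibitem{He07} L.~Hesselholt, \emph{On the $K$-theory of the coordinate axes in the plane}, Nagoya Math. J. 185 (2007).

\bibitem{HM97a} L.~Hesselholt and I.~Madsen, \emph{On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology 36 (1997).

\bibitem{HM97b} L.~Hesselholt and I.~Madsen, \emph{Cyclic polytopes and $K$-theory of truncated polynomial algebras}, Invent. Math. 130 (1997).

\bibitem{HN} L.~Hesselholt and T.~Nikolaus, \emph{Algebraic $K$-theory of planar cuspidal curves}, Contemp. Math. 749 (2020).

\bibitem{Il} L.~Illusie, \emph{Perversit\'e et variation}, Manuscripta Math. 112 (2003).

\bibitem{Mi} J.~S.~Milne, \emph{Values of zeta functions of varieties over finite fields}, Amer. J. Math. 108 (1986).

\bibitem{Mo} B.~Morin, \emph{Milne's correcting factor and derived de Rham cohomology}, Doc. Math. 21 (2016); part II, Doc. Math. 22 (2017).

\bibitem{Po} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. (2) 160 (2004).

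\bibitem{Se} J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).

\bibitem{Sp} M.~Speirs, \emph{On the $K$-theory of truncated polynomial algebras, revisited}, Adv. Math. 366 (2020).

\bibitem{Su} Y.~J.~F.~Sulyma, \emph{Floor, ceiling, slopes, and $K$-theory}, arXiv:2110.04978.

\end{thebibliography}

\end{document}
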